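# Large derivatives for rational maps: line fields, area and Mañé's theorem without summability

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each degree $d$ there is a constant $K(d)$ with the following property. Suppose a rational map $f$ of degree $d$ satisfies $\liminf_n|Df^n(f(c))|>K(d)$ at every recurrent critical point $c$ in its Julia set. Then the Julia set carries no invariant line field, unless $f$ is a Lattès map. It has zero area or is the whole sphere, and $f$ has no Cremer points, Siegel discs or Herman rings. No growth rate and no a priori bounds are assumed. These results follow from a theorem about arbitrary rational maps, which sharpens Mañé's theorem. We also obtain the complex analogue of the Bruin–Rivera-Letelier–Shen–van Strien theorem on invariant densities.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$, and let $|Df|$ be its spherical derivative. The *large derivatives condition* is
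$$|Df^n(v)|\to\infty\quad\text{for every critical value }v\in J.\tag{LD}$$
For interval maps whose periodic points are all repelling, (LD) yields an absolutely continuous invariant probability [BRSS]. We settle the corresponding problem for rational maps. We also prove the no invariant line fields conjecture for all maps satisfying (LD).

### Best previous results

* **No recurrence.** Mañé [Ma] proved that pull-backs of small discs shrink at every non-parabolic point of $J$ outside the $\omega$-limit sets of the recurrent critical points. For the measure theory of non-recurrent maps see [U].

* **Summability.** Suppose $\sum_n|Df^n(v)|^{-1}<\infty$ for all critical values $v\in J$. Rivera-Letelier [R] proved that $f$ is backward contracting, and that $J$ has zero area unless it is the sphere. Rivera-Letelier and Shen [RS1] constructed invariant densities when there are no parabolic cycles. Earlier work in this direction includes [P, BS, GS]. The results of Levin, Avila and Makienko on line fields and instability [Le, Av, Mak] also use summability conditions.

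* **(LD) with a priori bounds.** Li and Shen [LS] proved that (LD) implies backward contraction for polynomials that are at most finitely renormalizable and have only hyperbolic cycles. Unicritical polynomials with a priori bounds are treated in [RS2].

The real proof uses the one-sided Koebe principle, which has no complex analogue (see [LS]), and a priori bounds are unavailable for general rational maps. The recent papers [X1, X2] still rely on the criteria of [R] and [LS].

### New results

A critical point $c\in J$ is *exposed* if no $f^n(c)$ with $n\ge1$ is critical. Let $\mathcal C$ be the set of exposed critical points, and put $v_c=f(c)$. For $c,c'\in\mathcal C$, write $c\to c'$ if $c'\in\omega(c)$. This relation is transitive. The *class* of $c$ is $[c]=\{c\}\cup\{c':c\to c'\to c\}$. Define
$$\Lambda(c)=\lim_{\rho\to0}\ \inf\{|Df^n(v_c)|:\ n\ge1,\ f^n(c)\text{ is within distance }\rho\text{ of }[c]\},$$
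where $\inf\emptyset=\infty$. Then $\Lambda(c)\ge\liminf_n|Df^n(v_c)|$, and $\Lambda(c)=\infty$ if $c$ is not recurrent.

A *pull-back* of a set $U$ by $f^n$ is a component of $f^{-n}(U)$. A point $y\in J$ is *conical* if, for some $\rho>0$ and infinitely many $n$, the map $f^n$ sends a neighbourhood of $y$ conformally onto the spherical disc of radius $\rho$ about $f^n(y)$.

**Theorem A.** *For each $d\ge2$ there is $K(d)$ such that the following holds for every rational map of degree $d$. Put*
$$\Omega=\bigcup\{\omega(c):c\in\mathcal C,\ \Lambda(c)\le K(d)\}.$$

1. *Every $x\in J\setminus\Omega$ that is not a parabolic periodic point has a neighbourhood whose pull-backs by $f^n$ have diameters tending to $0$ uniformly as $n\to\infty$.*
2. *$\Omega$ contains all Cremer points and the boundaries of all Siegel discs and Herman rings. The map $f$ is uniformly expanding on every compact forward invariant subset of $J\setminus\Omega$ that contains no critical or parabolic points.*
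3. *Lebesgue almost every $y\in J$ is conical or satisfies $\omega(y)\subset\Omega$.*

Thus, for shrinking and expansion, the only recurrent critical points that matter are those returning with derivative bounded in terms of the degree.

**Corollary B.** *Suppose $\Lambda(c)>K(d)$ for all $c\in\mathcal C$. This holds under (LD), and more generally if $\liminf_n|Df^n(f(c))|>K(d)$ for every recurrent critical point $c\in J$. Then:*

* *$f$ has no Cremer points, Siegel discs or Herman rings;*
* *either $J$ has zero area, or $J$ is the sphere and $f$ is ergodic;*
* *$J$ carries no invariant line field, unless $f$ is a Lattès map.*

Let $\widetilde B(c,\delta)$ be the component containing $c$ of the preimage of the spherical disc of radius $\delta$ about $f(c)$. Following [R], $f$ is *backward contracting with constant $r$* if the following holds for all small $\delta$ and all critical points $c\in J$: every pull-back of $\widetilde B(c,r\delta)$ within distance $\delta$ of a critical value has diameter less than $\delta$.

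**Theorem C.** *For $d\ge2$ and $r>1$ there is $K(d,r)$ such that, if $\liminf_n|Df^n(v)|>K(d,r)$ for all critical values $v\in J$, then $f$ is backward contracting with constant $r$.*

**Corollary D.** *Let $f$ satisfy (LD) and have no parabolic cycles. Then the Hausdorff dimension $h$ of $J$ equals its hyperbolic dimension, and $J$ carries a unique conformal probability measure $\mu$ of exponent $h$. There is a unique invariant probability absolutely continuous with respect to $\mu$, and it is super-polynomially mixing. If $J$ is connected, it is locally connected.*

**Corollary E.** *There is an absolute constant $K_*$ with the following property. If $f(z)=z^2+a$, $a\in J$ and $\liminf_n|Df^n(a)|>K_*$, then $f$ is not infinitely renormalizable, and the Mandelbrot set is locally connected at $a$.*

### Method

The starting point is the idea of backward contraction in [R]: when a pull-back first meets a critical value it is so small that the argument can restart at the critical point. The difficulty is to prove this at one initial scale.

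We treat all hyperbolic discs of radius $1$ in a neighbourhood of the critical set simultaneously. By induction on time, their pull-backs $W$ satisfy
$$\operatorname{diam}W\le C\operatorname{dist}(W,v)+\text{a small error}.$$
Chaining this inequality three times, starting at the critical value $v$, controls the first critical encounter of a disc of radius $3$. The chain loses a constant. That loss is absorbed when the argument restarts, so it does not accumulate and no series has to converge.

Covering a disc by smaller discs inside an induction on time comes from Mañé's proof [Ma, ST]. The comparison of consecutive scales in §5 is modelled on the area estimates in [R, §7].

## 2. Preliminaries

We use the standard Fatou–Julia theory [Mi]. Let $P$ be the finite set of parabolic periodic points. Sullivan's theorem and the classification of Fatou components give:

**(F)** If an orbit in the Fatou set accumulates at $x\in J$, then $x\in P$.

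### Coordinates

Choose a repelling cycle $O$ with at least three points that is met by no critical orbit. When a point $x$ is under study, require also $x\notin O$. Rotate the sphere so that $\infty\in O$. Pull-backs of sets disjoint from $O$ then lie in $\mathbb C$.

From now on $D(a,r)$, $\operatorname{diam}$, $\operatorname{dist}$ and $f'$ are Euclidean, and the superscript $\#$ denotes spherical quantities. The spherical metric is $|dw|/\sigma(w)$, where $\sigma(w)=1+|w|^2$. For $c\in\mathcal C$ put
$$\sigma_c=\sigma(v_c),\qquad \Delta_c(t)=D(v_c,\sigma_ct).$$
Let $V_c(t)$ be the component of $f^{-1}(\Delta_c(t))$ containing $c$.

### Critical relations

Critical points in $J$ are not periodic. Hence there is $M\ge0$ such that no critical point in $J$ is mapped to a critical point by $f^k$ with $k>M$. If all critical points in $J$ are exposed, take $M=0$. The reader may keep this case in mind.

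Let $E$ be the finite set of points $f^k(c)$, $k\ge1$, such that $c\in J$ is critical and $f^{k+i}(c)$ is critical for some $i\ge0$. Put
$$Z_c=f^{-M}(c)\quad(c\in\mathcal C),\qquad Z=\bigcup_{c\in\mathcal C}Z_c .$$
By the choice of $M$, both $Z$ and $f^{-M}(E)$ are disjoint from $E$. Points of $Z$ are not periodic. For $z\in Z$ and $1\le i\le M$, exposedness shows that $f^i(z)$ is neither in $Z$ nor equal to any $v_c$ with $c\in\mathcal C$.

Put $g=f^{M+1}$. Its local degree $\ell_z$ at $z\in Z$ is at most $L=2^{2d-2}$, because the orbit of $z$ visits each critical point at most once. Put $R=3^L$.

For small $t$, the pull-backs of $V_c(t)$ by $f^M$ are neighbourhoods $U_z(t)$ of the points $z\in Z_c$. Call the pull-backs of $V_c(t)$ by $f^k$, $0\le k<M$, *short sets*. Fix $t_*>0$ so small that the following hold for $t\le Rt_*$.

* There is a coordinate $\psi_z$ mapping $U_z(t)$ conformally onto $D(0,t^{1/\ell_z})$, with $g=v_c+\sigma_c\psi_z^{\ell_z}$.
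* The sets $U_z(t)$ are pairwise disjoint, and disjoint from $O$ and from all short sets.
* Every short set $H$ satisfies $\operatorname{diam}H\le\operatorname{dist}(H,v_c)$ for all $c\in\mathcal C$.

### Cells and tiles

Let $U$ be a bounded simply connected domain disjoint from $O$, with hyperbolic density $\lambda_U$ of curvature $-1$. A *cell* of $U$ is a hyperbolic disc $B$ of radius $1$. Write $B'$ and $B''$ for the concentric discs of radii $2$ and $3$.

A *branch of order $n\ge0$* is a holomorphic map $\varphi$ with $f^n\circ\varphi=\mathrm{id}$. If $\varphi$ is a branch defined on $B''$, we call $\varphi(B)$ a *tile*. By Koebe's theorems there is an absolute constant $C_0\ge1$ such that:

**(K1)** $\operatorname{diam}\varphi(B)\le C_0|\varphi'(a)|/\lambda_U(a)$ for every $a\in B'$.

**(K2)** With $s=\operatorname{diam}\varphi(B)/C_0$, we have $D(y,s)\subset\varphi(B')$ for $y\in\varphi(B)$, and $D(y,s)\subset\varphi(B'')$ for $y\in\varphi(B')$.

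For $t\le t_*$, let $B_z(t)$ be the cell of $U_z(Rt)$ centred at $z$. Since $R^{-1/\ell_z}\le1/3<\tanh(1/2)$,
$$U_z(t)\subset B_z(t).\tag{1}$$

**Lemma 1.** *Let $x\in J\setminus(P\cup O)$ and $\eta>0$. If $U\ni x$ is small enough, then no iterate maps a spherical disc of radius $\eta$ into $U$, and all tiles arising from $U$ have spherical diameter less than $\eta$.*

*Proof.* If the first assertion fails, there are a disc $D$ and integers $n_k$ with $f^{n_k}\to x$ uniformly on $D$. Necessarily $n_k\to\infty$. If $D$ met $J$, its images would eventually contain $J$. So $D$ lies in the Fatou set, contradicting (F).

A tile of spherical diameter at least $\eta$ contains a point $y$ with $\operatorname{dist}^\#(y,\infty)\ge\eta/3$. By (K2), an iterate maps $D(y,\eta/C_0)$ into $U$. This disc contains a spherical disc whose radius depends only on $\eta$, so the second assertion follows from the first. ∎

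**Lemma 2.** *Let $W$ be a pull-back of a cell $B$ by $f^n$. Let $W_j$ be the pull-back of $B''$ by $f^j$ containing $f^{n-j}(W)$. Then either $W$ is a tile of order $n$, or there is a **first hit**: an index $j<n$, a branch $\varphi$ of order $j$ with $W_j=\varphi(B'')$, and a critical point $c\in W_{j+1}$.*

*In the second case, suppose $c\in\mathcal C$ and $W_j\subset\Delta_c(s)$ with $s\le t_*$. Then $f^{n-j-1}(W)\subset V_c(s)$. If $n\le j+M$, then $W$ lies in a short set of $V_c(s)$. Otherwise $f^{n-j-M-1}(W)\subset U_z(s)$ for some $z\in Z_c$.*

*Proof.* Take the least $j$, if there is one, for which $W_{j+1}$ contains a critical point. An unbranched covering of a disc is conformal, which gives the dichotomy. The rest follows from the definitions. ∎

## 3. The main estimate

Put
$$C_1=3(1+C_0)^2,\qquad K_0=C_0C_1R.$$
For $0<\theta\le1$, call a sequence $S_1,\dots,S_p$ of disjoint subsets of $\mathcal C$ *$\theta$-admissible* if the following hold.

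**(A1)** If $c\in\mathcal C$ and $c\to c'\in S_i$, then $c\in S_1\cup\dots\cup S_i$.

**(A2)** There is $\rho>0$ such that $|Df^n(v_c)|\ge K_0/\theta$ whenever $c\in S_i$, $n\ge1$ and $\operatorname{dist}^\#(f^n(c),S_i)<\rho$.

The empty sequence is allowed. For $x\in J$, let $S(x)$ be the set of $c\in\mathcal C$ such that $x$ lies in the closure of the orbit of $v_c$.

**Proposition 3.** *Let $S_1,\dots,S_p$ be $\theta$-admissible and let $\eta>0$. There are positive numbers $t_1,\dots,t_p<\min(\eta,t_*)$ with the following property.*

*Fix $i$ and $0<t\le t_i$, and put $S=S_1\cup\dots\cup S_i$. Set $t(c)=t$ for $c\in S_i$, and $t(c)=t_h$ for $c\in S_h$ with $h<i$. Then every cell $B=B_z(t)$ with $z\in Z_{c'}$, $c'\in S_i$, satisfies:*

**(a)** *All pull-backs of $B$ have spherical diameter less than $\eta$.*

**(b)** *If $\varphi$ is a branch on $B''$ and $c$ is a critical point with $f(c)\in\varphi(B'')$, then $c\in S$ and $\varphi(B'')\subset\Delta_c(\theta\,t(c))$.*

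*Moreover, if $x\in J\setminus(P\cup E)$ and $S(x)\subset S_1\cup\dots\cup S_p$, then (a) and (b) hold, with $i=p$ and $t=t_p$, for some cell $B_x$ centred at $x$.*

*Proof.* Let $\mathcal U$ consist of the domains $U_z(R\,t(c'))$ with $z\in Z_{c'}$ and $c'\in S$. For the last assertion, add a small disc $U_x$ about $x$. Call $z$, respectively $x$, the centre of the domain. In this proof, cells and tiles are those arising from members of $\mathcal U$, and short sets are those of the sets $V_c(t(c))$, $c\in S$. Put
$$e_c=\theta\sigma_c\,t(c)/C_1 .$$

**Step 1: choice of scales.** Choose $t_1,\dots,t_p$ and then $U_x$ successively, each sufficiently small in terms of the previous choices. By Lemma 1, we can make all tiles and short sets have spherical diameter less than $\eta$. We claim that we can also ensure the following, for every $i$, every $t\le t_i$, every cell $B$ and every branch $\varphi$ on $B''$.

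**(H1)** If $c$ is critical and $f(c)\in\varphi(B'')$, then $c\in S$.

**(H2)** If $c\in S$ and $v_c\in\varphi(B')$, then $\operatorname{diam}\varphi(B)\le e_c$.

Let $B$ be a cell of $U\in\mathcal U$, let $w$ be the centre of $U$, and let $n$ be the order of $\varphi$. We require $U$ to avoid $E$. We also require it to avoid the closure of each critical value orbit whose closure does not contain $w$.

In (H1) we have $f^{n+1}(c)\in U$, so $w$ lies in the closure of the orbit of $f(c)$. Since $w\in J\setminus P$, (F) gives $c\in J$. None of $f(c),\dots,f^n(c)$ is critical, and $f^{n+1}(c)\notin E$. Therefore $c$ is exposed. If $w=x$, then $c\in S(x)\subset S$. If $w\in Z_{c'}$, then $c'=f^M(w)$ lies in the closure of the orbit of $v_c$. As $c$ is exposed, $c\to c'$, and (A1) gives $c\in S$.

We turn to (H2). Let $c\in S_h$. By the preceding paragraph, either $w=x$, or $w\in Z_{c'}$ with $c'\in S_k$ and $h\le k\le i$.

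Suppose $w=x$ or $h<k$. Then $t(c)=t_h$ was fixed before the size of $U$. If (H2) failed, (K2) would show that $f^n$ maps $D(v_c,e_c/C_0)$ into $U$. Lemma 1 excludes this when $U$ is small.

Suppose $h=k$. Put $s=t(c)=t(c')$, $a=f^n(v_c)\in B'$ and $m=n+M+1$. The Schwarz–Pick lemma for $g:U\to\Delta_{c'}(Rs)$ gives
$$|g'(a)|/\lambda_U(a)\le\sigma_{c'}Rs/2 .$$
If $t_k$ is small, then $f^m(c)=f^M(a)$ is within distance $\rho$ of $c'$, and $\sigma(g(a))\ge\sigma_{c'}/2$. By (A2),
$$|(f^m)'(v_c)|=|Df^m(v_c)|\,\frac{\sigma(g(a))}{\sigma_c}\ge\frac{K_0\sigma_{c'}}{2\theta\sigma_c}.$$
Since $\varphi'(a)=g'(a)/(f^m)'(v_c)$, property (K1) gives
$$\operatorname{diam}\varphi(B)\le C_0R\,\theta\sigma_cs/K_0=e_c .$$
This proves the claim.

It follows that every nonempty subset $T$ of a tile or of a short set satisfies
$$\operatorname{diam}T\le C_0\operatorname{dist}(T,v_c)+e_c\qquad\text{for all }c\in S.\tag{2}$$
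For a tile $\varphi(B)$, use (H2) if $v_c\in\varphi(B')$ and (K2) otherwise. For a short set, use the choice of $t_*$.

**Step 2: induction.** We prove the following two statements for all $n\ge0$, simultaneously for all cells.

**(I$_n$)** Every pull-back of a cell by $f^n$ is contained in a tile or in a short set.

**(II$_n$)** If $B$ is a cell, $\varphi$ is a branch of order $n$ on $B''$, $c\in S$ and $v_c\in\varphi(B'')$, then $\varphi(B'')\subset\Delta_c(\theta\,t(c))$.

*(I$_n$) implies (II$_n$).* Let $a_0=\varphi^{-1}(v_c)$ and let $a_3\in B''$ be arbitrary. The hyperbolic geodesic from $a_0$ to $a_3$ lies in $B''$ and has length less than $6$. Divide it into three arcs $\gamma_k=[a_k,a_{k+1}]$ of length less than $2$. Each arc lies in the cell centred at its midpoint. So the connected set $\varphi(\gamma_k)$ lies in a pull-back of a cell by $f^n$, and by (I$_n$) it satisfies (2). The numbers $u_k=|\varphi(a_k)-v_c|$ therefore satisfy
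$$u_0=0,\qquad u_{k+1}\le(1+C_0)u_k+e_c .$$
Hence $u_3<C_1e_c=\theta\sigma_c\,t(c)$, as required.

*The statements (I$_j$) and (II$_j$) for all $j<n$ imply (I$_n$).* Let $W$ be a pull-back of a cell by $f^n$. If $W$ is a tile, which is always the case for $n=0$, we are done. Otherwise there is a first hit, at an index $j<n$ and a critical point $c$. By (H1), $c\in S$. By (II$_j$), $W_j\subset\Delta_c(t(c))$. By Lemma 2 and (1), either $W$ lies in a short set, or it lies in a pull-back by $f^{n-j-M-1}$ of a cell $B_z(t(c))$. In the latter case apply (I$_{n-j-M-1}$).

This completes the induction. Part (a) follows from (I$_n$), and part (b) from (H1) and (II$_n$). ∎

## 4. Proof of Theorem A, parts 1 and 2

Set
$$\kappa=10^{-3},\qquad \tau=\kappa^L,\qquad \theta_0=\tau^5,\qquad K(d)=K_0/\theta_0 .$$
The set $X=\Omega\cup P$ is closed and forward invariant.

Let $x\in J\setminus X$. If $\Lambda(c)\le K(d)$, then $c$ is recurrent, so the closure of its orbit is $\omega(c)\subset\Omega$. Thus $\Lambda>K(d)$ on $S(x)$. Also, $c\to c'\in S(x)$ implies $c\in S(x)$. Hence $S(x)$ is a union of classes. List them as $S_1,\dots,S_p$ in an order compatible with $\to$. This sequence is $\theta$-admissible for every $\theta\in[\theta_0,1]$.

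**Part 1.** We may assume $x\notin E$. Otherwise it suffices to treat the finitely many points of $f^{-M}(x)$, which lie outside $X\cup E$. Apply Proposition 3 with $\theta=1/2$ and $\eta=1$ to obtain $t_1,\dots,t_p$ and $B_x$.

Fix $\varepsilon>0$. Call a domain *good* if all its pull-backs by $f^n$ have spherical diameter less than $\varepsilon$ for all large $n$. We show that $B_x$ is good.

*Claim.* Let $B$ be one of the cells in the statement of Proposition 3, with its associated set $S$ and scales $t(c)$. If all the domains $U_z(t(c)/2)$ with $c\in S$ and $z\in Z_c$ are good, then $B$ is good.

First, the tiles $\varphi(B)$ shrink uniformly as their order tends to infinity. Indeed, the branches on $B''$ omit $O$ and so form a normal family. Since $B$ meets $J$, a nonconstant limit would give a disc meeting $J$ that arbitrarily high iterates map into $B''$. This is impossible, because its images eventually contain $O$.

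Now choose $N$ so that the pull-backs of the domains $U_z(t(c)/2)$ by $f^m$, $m\ge N$, have diameter less than $\varepsilon$. Let $W$ be a pull-back of $B$ by $f^n$. By Lemma 2 and (b), either $W$ lies in one of those pull-backs, or $W$ is a pull-back by $f^k$, with $0\le k\le N+M$, of a tile $\varphi(B)$ of order $n-k$. In the second case its diameter tends to zero uniformly as $n\to\infty$. This proves the claim.

A second application of Proposition 3, with $\eta=\varepsilon$, shows that the cells $B_z(t)$ are good for all sufficiently small $t$. Use the claim and (1), inducting on $i$ and, for each $i$, repeatedly doubling $t$. This shows that $B_z(t)$ is good whenever $z\in Z_c$, $c\in S_i$ and $t\le t_i$. One more application of the claim shows that $B_x$ is good. Since $B_x$ does not depend on $\varepsilon$, part 1 follows.

**Part 2.** Let $Q\subset J\setminus X$ be compact, forward invariant and free of critical points. By part 1 and compactness, there is $\rho>0$ such that pull-backs of the spherical discs of radius $\rho$ centred on $Q$ shrink uniformly. After decreasing $\rho$, all these pull-backs have diameter less than the distance from $Q$ to the critical set. Those taken along orbits in $Q$ are then univalent. The Schwarz lemma gives $\min_Q|Df^n|\to\infty$, so $f$ is uniformly expanding on $Q$. In particular, every Cremer cycle meets $\Omega$, and hence lies in it.

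Let $x$ be a boundary point of a rotation domain. Every neighbourhood of $x$ contains a closed disc inside the domain. The preimages of this disc under the rotation have diameters bounded below, so $x\in X$ by part 1. The boundary has no isolated points, $P$ is finite and $\Omega$ is closed. Hence the boundary lies in $\Omega$. ∎

## 5. Proof of Theorem A, part 3, and of Corollary B

### Reduction

Discard the countably many points whose orbit contains a critical or parabolic periodic point. Let $y\in J$ be a remaining point with $\omega(y)\not\subset\Omega$.

Then $\omega(y)\not\subset X$. Indeed, an $\omega$-limit set cannot be split into two disjoint nonempty closed forward invariant sets. So otherwise $\omega(y)$ would be a parabolic cycle, and by the flower theorem the orbit of $y$ would land on it.

Pick $x\in\omega(y)\setminus X$. As $f(\omega(y))=\omega(y)$, we may take $x\notin E$. List the classes of $S(x)$ as in §4.

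Suppose first that $\omega(y)\cap S(x)=\emptyset$. Apply Proposition 3 with $\eta$ so small that the orbit of $y$ avoids the sets $V_c(t(c))$. By (b) and Lemma 2, no pull-back of $B_x$ containing $y$ has a first hit. Thus $y$ is conical.

Otherwise, let $i$ be least with $\omega(y)\cap S_i\neq\emptyset$. For some integer $m\ge1$, the point $y$ belongs to the following forward invariant Borel set:

> $Y$ is the set of points of $J$ whose orbit contains no critical point, accumulates on $S_i$, and stays at spherical distance at least $1/m$ from $S_1\cup\dots\cup S_{i-1}$.

There are only countably many such sets. It suffices to prove that almost every point of each is conical.

### Univalent first entries

Put $Z^*=\bigcup_{c\in S_i}Z_c$ and $r_z(t)=t^{1/\ell_z}/|\psi_z'(z)|$. Apply Proposition 3 with $\theta=\theta_0$. Take $\eta$ so small that orbits in $Y$ avoid $V_c(t_h)$ for $c\in S_h$, $h<i$, and that
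$$D(z,r_z(t)/2)\subset U_z(t)\subset D(z,2r_z(t))\qquad(z\in Z^*,\ t\le t_i).$$
Define
$$s_k=\tau^{k+2}t_i,\qquad D_z^k=D(z,r_z(s_k)),\qquad D^k=\bigcup_{z\in Z^*}D_z^k .$$
The radius of $D_z^{k+1}$ is at most $\kappa$ times that of $D_z^k$. Hence
$$U_z(s_{k+1})\subset D_z^k\subset U_z(s_{k-1})\qquad(k\ge-1).$$
For each $k\ge0$ the doubled discs $2D_z^k$ are pairwise disjoint. Every orbit in $Y$ accumulates on $Z^*$, because $f$ maps each $\omega$-limit set onto itself. So it enters every $D^k$.

**Lemma 4.** *Let $k\ge1$ and $y\in Y\cap D^0$. Let $n\ge0$ be the first time with $f^n(y)\in D^{k+1}$, say $f^n(y)\in D_w^{k+1}$. Then there is a branch $\varphi_y$ of order $n$ on $D_w^{k-2}$ with $\varphi_y(f^n(y))=y$.*

*Proof.* We have $D_w^{k-2}\subset B_w(s_{k-3})$. Suppose the pull-back of this cell by $f^n$ containing $y$ has a first hit, at a critical point $c$. By (b) and the choice of $\eta$, we have $c\in S_i$. Also $W_j\subset\Delta_c(\theta_0s_{k-3})=\Delta_c(s_{k+2})$. The point $y\in D^0$ lies in no short set. So by Lemma 2 its orbit enters some $U_z(s_{k+2})\subset D^{k+1}$ before time $n$, a contradiction. ∎

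### An area recursion

For $k\ge0$, let $G_k$ be the set of $y\in D^k$ for which there are $w\in Z^*$ and a branch $\chi$ on $2D_w^0$ such that
$$y\in\chi(D_w^0),\qquad \chi(2D_w^0)\subset\bigcup_{z\in Z^*}2D_z^k .$$
These sets are open, $G_0=D^0$ and $G_{k+1}\subset G_k$. Put
$$N_k=(Y\cap D^k)\setminus G_k,\qquad b_k=\max_{z\in Z^*}\frac{\operatorname{area}(N_k\cap D_z^k)}{\operatorname{area}(D_z^k)} .$$
We claim that, with $C_2=25600$,
$$b_k\le\kappa^2b_{k+1}+C_2b_{k-1}\qquad(k\ge1).\tag{3}$$

Fix $z$, and let $r$ be the radius of $D_z^k$. Since $N_k\cap D_z^{k+1}\subset N_{k+1}$, this part of $N_k$ has area at most $\kappa^2b_{k+1}\pi r^2$.

Now let $y\in Y\cap(D_z^k\setminus D_z^{k+1})$, and take $n$, $w$ and $\varphi_y$ from Lemma 4. The points $f(y),\dots,f^M(y)$ lie in short sets, so $n>M$. Hence $z$ is a critical point of $f^n$, and it is not in the image of $\varphi_y$.

Let $\rho$ be the radius of $D_w^{k-1}$, and put $a=f^n(y)$ and $\rho_y=\rho|\varphi_y'(a)|$. Then $|a-w|\le\kappa\rho$, and $\varphi_y$ is univalent on $D(a,\rho/(2\kappa))$. The one-quarter theorem gives $\rho_y\le8\kappa r$. By the distortion theorem, $|\varphi_y'|$ is within a factor $2$ of $|\varphi_y'(a)|$ on $D(a,3\rho)$. Using the one-quarter theorem again on $D(a,\rho/2)$, we obtain
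$$D(y,\rho_y/8)\subset\varphi_y(D_w^{k-1}),\qquad \varphi_y(2D_w^{k-1})\subset D(y,6\rho_y)\subset2D_z^k .$$
Composing branches shows that
$$N_k\cap D(y,\rho_y/8)\subset\varphi_y(N_{k-1}\cap D_w^{k-1}).$$
So this set has area at most $4\pi b_{k-1}\rho_y^2$.

By the $5r$-covering lemma, countably many of the discs $D(y,\rho_y/40)$ are pairwise disjoint and have fivefold enlargements covering $Y\cap(D_z^k\setminus D_z^{k+1})$. They lie in $2D_z^k$, so $\sum\rho_y^2\le6400\,r^2$. Summing the area bounds proves (3).

Put $\beta=\sup_kb_k(2C_2)^{-k}\le1$. Since $b_0=0$, inequality (3) gives
$$\beta\le\left(2C_2\kappa^2+\tfrac12\right)\beta\le0.6\,\beta .$$
Thus $\beta=0$, and every $N_k$ has zero area.

### Conclusion

The orbit of almost every $y\in Y$ avoids all the sets $N_k$. As this orbit contains no critical point, $y$ is conical if one of its iterates is. So we may assume $y\in D^0$.

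Let $n_k$ be the first entry time of $y$ into $D^{k+1}$. Then $n_k\to\infty$ and $f^{n_k}(y)\in G_{k+1}$. Compose the branch from Lemma 4 with the branch $\chi$ in the definition of $G_{k+1}$. The result is a branch of order at least $n_k$ on one of the finitely many discs $2D_w^0$, and $y$ lies in the image of $D_w^0$. Hence $y$ is conical. This completes the proof of Theorem A. ∎

**Proof of Corollary B.** Here $\Omega=\emptyset$. The first assertion is Theorem A(2). By Theorem A(3), almost every point of $J$ is conical. The remaining assertions follow from this known theorem: if the conical set has positive area, then $J$ is the sphere, $f$ is ergodic, and $f$ has no invariant line field unless it is a Lattès map. See [RvS, Theorem 1.3 and the paragraph preceding it], which extends [Mc, Theorem 3.17]. ∎

## 6. Backward contraction and its consequences

**Proof of Theorem C.** Put
$$A=2r(16C_0)^L,\qquad \theta=\frac1{8A},\qquad K(d,r)=K_0/\theta .$$
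The hypothesis makes every critical point in $J$ exposed. So we take $M=0$, and there are no short sets. The one-term sequence $S_1=\mathcal C$ is $\theta$-admissible. Let $\delta$ be small and use Proposition 3 at the scale $t=A\delta$. Note that $\widetilde B(c,r\delta)\subset U_c(2r\delta)$.

Every pull-back of a set $U_c(2r\delta)$ is contained in $\varphi(U_{c'}(2r\delta))$ for some $c'\in\mathcal C$ and some branch $\varphi$ on $B''$, where $B=B_{c'}(t)$. This follows by induction on the order. If there is no first hit, it is immediate. After a first hit, (b) and Lemma 2 place the pull-back inside a pull-back of lower order of some $U_{c''}(\theta t)\subset U_{c''}(2r\delta)$.

So let $W\subset\varphi(U_{c'}(2r\delta))$, and suppose $\operatorname{dist}^\#(W,v)\le\delta$ for a critical value $v$.

If $v\in\varphi(B'')$, then (b) gives $W\subset D(v,\sigma(v)\delta/8)$.

If $v\notin\varphi(B'')$, then (K2) gives
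$$\operatorname{diam}\varphi(B)\le C_0\operatorname{dist}(W,v)\le2C_0\sigma(v)\delta .$$
The Schwarz lemma on $U_{c'}(t)\subset B$, in the coordinate $\psi_{c'}$, then gives
$$\operatorname{diam}W\le2(2r/A)^{1/L}\operatorname{diam}\varphi(B)\le\sigma(v)\delta/4 .$$

In both cases $\operatorname{diam}^\#W<\delta$ when $\delta$ is small. ∎

**Proof of Corollary D.** If $J$ contains no critical point, then $f$ is hyperbolic and the assertions are classical. Otherwise, Theorems A and C give three properties:

* $f$ has no neutral cycles;
* for every neighbourhood of the critical set, $f$ is uniformly expanding on the set of points of $J$ whose orbits avoid it;
* $f$ is backward contracting with every constant $r>1$.

Rivera-Letelier and Shen prove all the stated conclusions for rational maps with these three properties [RS1, Main Theorem, and the corollary "Local connectivity" in §2.2]. ∎

**Proof of Corollary E.** Since $a\in J$, the Julia set is connected, and there are no attracting or parabolic cycles in $\mathbb C$. If $K_*\ge K(2)$, Corollary B shows that all cycles in $\mathbb C$ are repelling.

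By [RS1, §2.2], there is $r\ge2$ such that the connected Julia set of a quadratic polynomial without neutral cycles is locally connected whenever the polynomial is backward contracting with constant $r$. Take also $K_*\ge K(2,r)$. Then $J$ is a dendrite.

Suppose $f$ has renormalizations of arbitrarily large period $q$. The small Julia sets $J_0\ni0$, $J_1=f(J_0),\dots,J_{q-1}$ are nondegenerate continua that $f$ permutes cyclically. Any two of them meet in at most one point [Mc, Theorem 7.3].

For each $\rho>0$, the number of the $J_i$ with diameter at least $\rho$ is bounded independently of $q$. To see this, choose a finite tree $T\subset J$ such that the natural retraction $J\to T$ moves points by less than $\rho/3$ [N, Chapter X]. Each such $J_i$ meets $T$ in a subtree of diameter at least $\rho/3$. It therefore contains an edge of a fixed fine subdivision of $T$, and different $J_i$ contain different edges.

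Thus $\min_i\operatorname{diam}^\#J_i\to0$ as $q\to\infty$. By Theorem A(1) and compactness, all pull-backs of sufficiently small discs centred on $J$ are uniformly small. Hence $\delta=\operatorname{diam}^\#J_1\to0$ as well.

Now $J_0\subset\widetilde B(0,r\delta)$. So $J_1$ lies in a pull-back of $\widetilde B(0,r\delta)$ by $f^{q-1}$ that contains the critical value $a$. Backward contraction gives $\operatorname{diam}^\#J_1<\delta$, a contradiction.

Finally, Yoccoz's theorem [H] states that the Mandelbrot set is locally connected at each of its parameters that is at most finitely renormalizable and has all finite cycles repelling. ∎

## References

[Av] A. Avila, *Infinitesimal perturbations of rational maps*, Nonlinearity 15 (2002).

[BRSS] H. Bruin, J. Rivera-Letelier, W. Shen, S. van Strien, *Large derivatives, backward contraction and invariant densities for interval maps*, Invent. Math. 172 (2008).

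[BS] H. Bruin, S. van Strien, *Expansion of derivatives in one-dimensional dynamics*, Israel J. Math. 137 (2003).

[GS] J. Graczyk, S. Smirnov, *Non-uniform hyperbolicity in complex dynamics*, Invent. Math. 175 (2009).

[H] J. H. Hubbard, *Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz*, in Topological Methods in Modern Mathematics, 1993.

[Le] G. Levin, *On an analytic approach to the Fatou conjecture*, Fund. Math. 171 (2002).

[LS] H. Li, W. Shen, *On non-uniform hyperbolicity assumptions in one-dimensional dynamics*, arXiv:0911.0464.

[Ma] R. Mañé, *On a theorem of Fatou*, Bol. Soc. Brasil. Mat. 24 (1993).

[Mak] P. Makienko, *Remarks on the Ruelle operator and the invariant line fields problem II*, Ergodic Theory Dynam. Systems 25 (2005).

[Mc] C. McMullen, *Complex Dynamics and Renormalization*, Princeton University Press, 1994.

[Mi] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.

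[N] S. Nadler, *Continuum Theory: An Introduction*, Marcel Dekker, 1992.

[P] F. Przytycki, *Iterations of holomorphic Collet–Eckmann maps: conformal and invariant measures*, Trans. Amer. Math. Soc. 350 (1998).

[R] J. Rivera-Letelier, *A connecting lemma for rational maps satisfying a no-growth condition*, Ergodic Theory Dynam. Systems 27 (2007); arXiv:math/0602390.

[RS1] J. Rivera-Letelier, W. Shen, *Statistical properties of one-dimensional maps under weak hyperbolicity assumptions*, Ann. Sci. Éc. Norm. Supér. 47 (2014); arXiv:1004.0230.

[RS2] J. Rivera-Letelier, W. Shen, *On Poincaré series of unicritical polynomials at the critical point*, arXiv:1210.8285.

[RvS] L. Rempe, S. van Strien, *Absence of line fields and Mañé's theorem for non-recurrent transcendental functions*, arXiv:0802.0666.

[ST] M. Shishikura, Tan Lei, *An alternative proof of Mañé's theorem on non-expanding Julia sets*, in The Mandelbrot Set, Theme and Variations, 2000.

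[U] M. Urbański, *Rational functions with no recurrent critical points*, Ergodic Theory Dynam. Systems 14 (1994).

[X1] *Absolute winning properties of exceptional sets for rational maps*, arXiv:2610.27796.

[X2] *Shrinking target problems for non-uniformly hyperbolic rational maps*, arXiv:2611.38653.
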